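\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}

\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\renewcommand{\theenumi}{\alph{enumi}}
\numberwithin{equation}{section}

\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\LL}{{\mathfrak L}}
\newcommand{\upto}{,\ldots,}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Fol}{\operatorname{Fol}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Krull dimension and random walks on linear groups}
\author{Claude}
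\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the return probability and the F\o lner function, up to constants in the exponent, of every finitely generated linear group over a commutative ring. If such a group is amenable and not virtually nilpotent, it behaves like one of the wreath products $(\ZZ/2)\wr\ZZ^k$ or $\ZZ\wr\ZZ^k$. For a metabelian group, the answer depends only on the Krull dimension of the derived subgroup and on whether its primes of maximal dimension are cyclotomic. The proof starts from the description of the Krull dimension by least terms of relations, due to Kemper and Trung.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a finitely generated group and let $\mu$ be a symmetric probability measure whose support is finite and generates $G$. The purpose of this paper is to determine the decay of the return probability $p(t) = \mu^{*2t}(e)$ when $G$ is {\em linear}, by which we mean a subgroup of $\GL_m(K)$ for some commutative ring $K$. At the same time we determine the F\o lner function $\Fol(r)$. For a fixed finite generating set $S$, this is the least size of a nonempty finite set $V \subseteq G$ with $|Vs \setminus V| \le |V|/r$ for all $s \in S$. We write $f \lesssim g$ if $f \le Cg$ for some constant $C$ and all large arguments, and $f \asymp g$ if $f \lesssim g \lesssim f$.

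The two extreme cases are classical. By Kesten \cite{Kesten}, $-\log p(t) \asymp t$ if and only if $G$ is not amenable. By Varopoulos, $p(t) \asymp t^{-D/2}$ if $G$ has polynomial growth of degree $D$ (see \cite{VSC}). In between, $-\log p(t) \asymp t^{1/3}$ holds for polycyclic groups of exponential growth \cite{Alexopoulos}, and more generally for solvable groups of finite rank and exponential growth \cite{PSC3}, \cite{KL}. Further behaviors were found by Pittet and Saloff-Coste \cite{PSC2} and by Erschler \cite{Erschler}. The wreath product $(\ZZ/2)\wr\ZZ^k$ satisfies
\begin{equation}\tag{I}\label{I}
-\log p(t) \asymp t^{\frac{k}{k+2}}, \qquad \log\Fol(r) \asymp r^k,
\end{equation}
and $\ZZ\wr\ZZ^k$ satisfies
\begin{equation}\tag{II}\label{II}
-\log p(t) \asymp t^{\frac{k}{k+2}}(\log t)^{\frac{2}{k+2}}, \qquad \log\Fol(r) \asymp r^k\log r.
\end{equation}
The return probability of free metabelian groups is also as in \eqref{II} \cite{SCZ}. For solvable groups in general there is no such list, since Brieussel and Zheng \cite{BZ} realize a continuum of behaviors. This leaves the problem of finding all behaviors of linear groups; see \cite{SC} for the background. To our knowledge it has remained open even for metabelian groups.

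The closest earlier work is that of Jacoboni \cite{Jacoboni}, who brought the Krull dimension into the subject. She showed that a metabelian group satisfies $-\log p(t) \lesssim t^{1/3}$ exactly when its Krull dimension is at most one. In higher dimension she obtained lower bounds for $p(t)$ when the derived subgroup is torsion, and upper bounds from sections resembling wreath products.

We solve the problem completely. Theorem~\ref{main} says that {\em every finitely generated amenable linear group that is not virtually nilpotent satisfies \eqref{I} or \eqref{II} for some integer $k \ge 1$}. For metabelian groups, Theorem~\ref{metabelian} reads off the case and the value of $k$ from the prime ideals in the support of the derived subgroup. For instance, Baumslag's finitely presented torsion-free metabelian group has $-\log p(t) \asymp t^{1/2}$, whereas comparison with its subgroup $\ZZ\wr\ZZ$ only gives the exponent $1/3$.

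Our starting point is an idea of Kemper and Trung \cite{KT}, which extends a result of Lombardi \cite{Lombardi}. They call a sequence $a_1 \upto a_k$ in a ring {\em independent over $\ZZ$} with respect to a monomial order if no integer polynomial vanishing at it has least coefficient $\pm1$. They prove that the Krull dimension of a finitely generated ring is the maximal length of such a sequence. We use this notion for counting. A nontrivial relation with coefficients in $\{0,\pm1\}$ has least coefficient $\pm 1$. So for an independent sequence, the $r^k$ monomials $a^\alpha$ with $0 \le \alpha_i < r$ have $2^{r^k}$ distinct subset sums. They can therefore play the role of the lamps of $(\ZZ/2)\wr\ZZ^k$, whether or not the group contains a wreath product.

For this to work, the monomials must be represented by short words, so the $a_i$ should be units coming from the group. An independent sequence of such units need not exist. As in \cite{KT}, we replace the monomial order by a weight, and we examine the least term of a relation. If its coefficient is not $\pm1$, we have independence. If it is $\pm1$, we show that the least term still dominates the others in an archimedean sense, unless the relation is cyclotomic. In the cyclotomic case one member of the sequence has to be the integer $2$. Only $\log r$ of its powers are short, and this is the source of the logarithm in \eqref{II}.

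Several ideas of the proof have precedents. The archimedean argument is an elementary substitute for the positivity of entropy of algebraic actions \cite{LSW}. The distinction between cyclotomic and other relations also occurs in the work of Erschler, Frisch and Rychnovsky \cite{EF}, \cite{EFR} on Poisson boundaries of linear groups. Bounding F\o lner sets from below by finding cubes in them goes back to Erschler \cite{Erschler} and Erschler and Zheng \cite{EZ}.

Section 1 contains the commutative algebra, and Section 2 converts it into estimates for random walks. Metabelian groups are treated in Section 3 and arbitrary linear groups in Section 4.

\section{Independent sequences of units}

In this section we attach a growth function to every finitely generated module over a Laurent polynomial ring, and we show that it counts sums of monomials.

Let $\Lambda = \Lambda_n = \ZZ[X_1^{\pm1} \upto X_n^{\pm1}]$. We write $|q|$ for the maximum norm of $q \in \ZZ^n$ and put $B_r = \{q \mid |q| \le r\}$. Throughout, $r \ge 2$ is an integer. Our growth functions belong to the scale
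\[
\mathcal F = \{\, r^k,\ r^k\log r \mid k = 0,1,2,\ldots\}.
\]
This scale is totally ordered by $\lesssim$, and maxima refer to this order. Every $F \in \mathcal F$ satisfies $F(Cr) \lesssim F(r)$ for each constant $C$.

Let $P$ be a prime of $\Lambda$, $A = \Lambda/P$ and $k = \dim A$. The transcendence degree of $A$ over its prime field is $k$ in positive characteristic and $k-1$ in characteristic zero. In the latter case the images of the monomials $X^q$ form a subgroup of $A^\times$ of rank at least $k-1$. We call $P$ {\em cyclotomic} if $A$ has characteristic zero and this rank is exactly $k-1$. Put
\[
F_P(r) = \begin{cases} r^{k-1}\log r & \text{if $P$ is cyclotomic,}\\ r^k & \text{otherwise.}\end{cases}
\]
For a finitely generated $\Lambda$-module $M \neq 0$, let $F_M$ be the maximum of the $F_P$ with $P$ in the support of $M$, and let $F_0 = 1$. For every submodule $M' \subseteq M$ we have
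\begin{equation}\label{exact}
F_M = \max(F_{M'},F_{M/M'}).
\end{equation}

A finite family $(d_i)$ in an abelian group is {\em dissociated} if $\sum \varepsilon_id_i = 0$ with $\varepsilon_i \in \{0,\pm1\}$ implies that all $\varepsilon_i$ vanish. Equivalently, its subset sums are distinct. A family is dissociated if its image under some homomorphism is. As explained in the introduction, the monomials in an independent sequence over $\ZZ$ are dissociated.

\begin{ex}
The rings $\ZZ[x^{\pm1},2^{-1}]$, $\ZZ[x^{\pm1}]$ and $\ZZ[x^{\pm1},(1+x)^{-1}]$ all have dimension two, and $x,2$ is an independent sequence in each of them. In the first ring it consists of units. In the second ring there are no two multiplicatively independent units. In the third ring the units $x, 1+x$ are multiplicatively independent, but they satisfy the relation $1+Y_1-Y_2$. So they are dependent with respect to every monomial order.
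\end{ex}

To deal with the third ring we need two lemmas. The first one is of the type that produces independence sets of positive density in entropy theory (compare \cite{KerrLi}).

\begin{lemma}\label{standard}
Suppose that a family $d_1 \upto d_s$ in an abelian group has at least $e^{s/8}$ distinct subset sums. Then it has a dissociated subfamily with at least $s/100$ members.
\end{lemma}

\begin{proof}
Fix a monomial order in $s$ variables that refines the degree. The {\em value} of a monomial with exponent $\gamma \in \NN^s$ is $\sum\gamma_id_i$. Call a monomial {\em standard} if it is the least monomial having its value. Every divisor of a standard monomial is standard. Every subset sum is the value of a standard monomial of degree at most $s$.

There are $\binom sj^2$ monomials of degree at most $s$ that involve exactly $j$ variables. With $H(x) = -x\log x-(1-x)\log(1-x)$ we have
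\[
\sum_{j \le s/100}\binom sj^2 \le e^{2H(1/100)s} < e^{s/8}.
\]
Hence some standard monomial involves more than $s/100$ variables. Its squarefree divisors are standard, so they have distinct values.
\end{proof}

Let $\TT$ be the unit circle. The logarithmic Mahler measure of a nonzero Laurent polynomial $f \in \ZZ[Y_1^{\pm1} \upto Y_k^{\pm1}]$ is $m(f) = \int_{\TT^k}\log|f| \ge 0$. We will use the theorem of Boyd \cite{Boyd} and Smyth \cite{Smyth}: if $m(f) = 0$, then $f$ is, up to sign and a monomial factor, a product of polynomials $\Phi(Y^\gamma)$ with $\Phi$ cyclotomic and $\gamma \neq 0$.

\begin{lemma}\label{hypersurface}
If $m(f) > 0$, there is a constant $C$ such that for every $r$ the ring $\ZZ[Y_1^{\pm1} \upto Y_k^{\pm1}]/(f)$ contains a dissociated family of at least $r^k/100$ monomials $Y^\alpha$ with $|\alpha| \le Cr$.
\end{lemma}

\begin{proof}
Choose a primitive weight vector in $\ZZ^k$ that gives distinct weights to the monomials of $f$. A monomial change of variables affects neither the hypothesis nor the assertion, so we may assume that the weight is the degree in $Y_k$. After dividing by a monomial we have
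\[
f = c+f_1(Y')Y_k+\cdots+f_l(Y')Y_k^l, \qquad c \in \ZZ\setminus\{0\}, \quad Y' = (Y_1 \upto Y_{k-1}).
\]

Suppose that $|c| > 1$. The part of least weight of any nonzero multiple of $f$ is divisible by $c$. So no such multiple has all its coefficients in $\{0,\pm1\}$, and every finite family of distinct monomials is dissociated.

Now suppose that $|c| = 1$. By Jensen's formula, $m(f)$ is the integral over $\theta \in \TT^{k-1}$ of $\sum\log(1/|y|)$, where $y$ runs over the roots of $f(\theta,Y_k)$ in the open unit disk. So there is such a root for some $\theta$. By continuity of roots, there are $\lambda < 1$ and a nonempty open set $U \subseteq \TT^{k-1}$ such that $f(\theta,Y_k)$ has a root $y$ with $0 < |y| \le \lambda$ for every $\theta \in U$. Choose $N$ so large that $\lambda^N < 1/3$ and that $U$ contains a product $U_0$ of arcs of length $2\pi/N$.

Let $s = r^{k-1}$. Identify $\{0,1\}^s$ with the set of polynomials in $Y'$ having coefficients $0,1$ and degree less than $r$ in each variable. Let $\mathcal K$ be a maximal subset in which any two members differ in at least $s/4$ coefficients. By Hoeffding's inequality, a Hamming ball of radius $s/4$ has at most $2^se^{-s/8}$ points. Hence $|\mathcal K| \ge e^{s/8}$. We claim that the polynomials
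\[
\sum_{j=0}^{r-1}g_j(Y_1^N \upto Y_{k-1}^N)\,Y_k^{Nj}, \qquad g_0 \upto g_{r-1} \in \mathcal K,
\]
are distinct modulo $f$.

Assume that the difference of two of them is a nonzero multiple of $f$. Let $h_j$ be the differences of the corresponding $g_j$, and let $i$ be the least index with $h_i \ne 0$. Evaluating at $(\theta,y)$ gives
\[
|h_i(\theta^N)| \le \sum_{j>i}\lambda^{N(j-i)}|h_j(\theta^N)| \qquad \text{for all } \theta \in U_0.
\]
The map $\theta \mapsto \theta^N$ carries the normalized measure of $U_0$ to that of $\TT^{k-1}$. Taking $L^2$-norms and using Parseval's identity, we get $\sqrt s/2 \le \sqrt s\,\lambda^N/(1-\lambda^N)$. This contradicts $\lambda^N < 1/3$ and proves the claim.

Thus the $r^k$ monomials $Y^{N\alpha}$ with $0 \le \alpha_i < r$ have at least $e^{r^k/8}$ distinct subset sums modulo $f$. The assertion follows from Lemma~\ref{standard}.
\end{proof}

\begin{prop}\label{domain}
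For every prime $P$ of $\Lambda$ there is a constant $C$ such that, for all $r$, the ring $A = \Lambda/P$ contains a dissociated family of at least $F_P(r)/C$ elements of the form $jX^q$ with $1 \le j \le r$ and $q \in B_{Cr}$.
\end{prop}

\begin{proof}
Let $k = \dim A$. The images of $X_1 \upto X_n$ contain a transcendence basis. In positive characteristic this basis $a_1 \upto a_k$ is independent over $\ZZ$, and we take the monomials $a^\alpha$ with $0 \le \alpha_i < r$.

In characteristic zero let $a_1 \upto a_{k-1}$ be the basis. The elements $2^ia^\alpha$ with $1 \le 2^i \le r$ and $0 \le \alpha_j < r$ are dissociated. This settles the cyclotomic case.

If $P$ is not cyclotomic, there is a monomial $a_k$ such that $a_1 \upto a_k$ are multiplicatively independent. The kernel of the map $\ZZ[Y_1^{\pm1} \upto Y_k^{\pm1}] \to A$, $Y_i \mapsto a_i$, is a prime of height one, so it is generated by one polynomial $f$. If $m(f) = 0$, the theorem of Boyd and Smyth shows that $a^\gamma$ is a root of unity for some $\gamma \ne 0$, which is impossible. So Lemma~\ref{hypersurface} applies.
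\end{proof}

For a finite subset $E$ of a $\Lambda$-module we put
\[
\Sigma(E;r,L) = \Big\{\sum_{z \in E,\ q \in B_r} a_{z,q}X^qz \ \Big|\ a_{z,q} \in \ZZ,\ |a_{z,q}| \le L\Big\}.
\]
The next theorem shows that Proposition~\ref{domain} is optimal.

\begin{theorem}\label{module}
Let $M \ne 0$ be a $\Lambda$-module generated by a finite set $E$.
\begin{enumerate}
\item There is a constant $C$ such that, for all $r$, there is a dissociated family of at least $F_M(r)/C$ elements $jX^qz$ with $z \in E$, $1 \le j \le r$ and $q \in B_{Cr}$.
\item For every fixed $a \ge 1$ we have $\log|\Sigma(E;r,r^a)| \lesssim F_M(r)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Choose $P$ in the support of $M$ with $F_P = F_M$. Then $P$ lies in the support of $\Lambda z$ for some $z \in E$. So there is a homomorphism $\Lambda z \to \Lambda/P$ with $z \mapsto 1$, and Proposition~\ref{domain} applies.

(b) By primary decomposition, $M$ embeds into a finite direct sum of quotients that have only one associated prime each. So we may assume that $M$ has a single associated prime $P$. Then $P^hM = 0$ for some $h$. Let $k = \dim\Lambda/P$.

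Suppose that $P$ contains a prime number $\ell$. By Noether normalization there are $y_1 \upto y_k \in \Lambda$ such that $M$ is a finite module over $(\ZZ/\ell^h)[y_1 \upto y_k]$. Choose generators that include $E$, and represent the action of each $X_i^{\pm1}$ on them by a matrix of polynomials. Then each $X^qz$ with $q \in B_r$ is a combination of the generators with coefficients of degree $O(r)$. The number of such combinations is $e^{O(r^k)}$.

Suppose that $P \cap \ZZ = 0$. Then $M$ embeds into $M\otimes\QQ$, which is a finite module over a polynomial ring $\QQ[y_1 \upto y_{k-1}]$ with $y_i \in \Lambda\otimes\QQ$. Choose generators and matrices as before, and let $b$ be a common denominator of the matrices. Every element of $b^{nr}\Sigma(E;r,r^a)$ is a combination of the generators whose coefficients are integer polynomials of degree $O(r)$, with coefficients of size $e^{O(r)}$. The number of such combinations is $e^{O(r^{k-1}\cdot r)}$. This is the assertion if $P$ is not cyclotomic.

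Finally, let $P$ be cyclotomic. Then the group of monomials has a subgroup of finite index with a basis $v_1 \upto v_{k-1},u_1 \upto u_{n-k+1}$ such that all $u_j-1$ lie in $P$. For $q \in B_r$ we can write $X^q = X^{q_0}v^\beta u^\gamma$, where $q_0$ lies in a fixed finite set and $|\beta|,|\gamma| = O(r)$. On $M$ we have
\[
u_j^{\gamma_j} = \sum_{i<h}\binom{\gamma_j}{i}(u_j-1)^i.
\]
So every element of $\Sigma(E;r,r^a)$ is an integer combination of the $O(r^{k-1})$ elements $X^{q_0}v^\beta\prod_j(u_j-1)^{i_j}z$, with coefficients of size $r^{O(1)}$. The number of such combinations is $e^{O(r^{k-1}\log r)}$.
\end{proof}

\begin{cor}\label{restriction}
Let $M$ be a finitely generated $\Lambda_n$-module, and let $\Lambda_{n'}$ act on $M$ through a homomorphism $\ZZ^{n'} \to \ZZ^n$. Then $F_{M'} \lesssim F_M$ for every finitely generated $\Lambda_{n'}$-submodule $M'$ of $M$.
\end{cor}

\begin{proof}
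We may assume $M' \neq 0$. Let $E'$ generate $M'$, and let $E \supseteq E'$ generate $M$. By Theorem~\ref{module}(a), the set $\Sigma(E';Cr,r^2)$ has at least $2^{F_{M'}(r)/C}$ elements. It is contained in $\Sigma(E;C'r,r^a)$ for suitable constants $C'$ and $a$. Now apply Theorem~\ref{module}(b).
\end{proof}

\section{Dissociated sets and random walks}

In this section we show that the two parts of Theorem~\ref{module} give matching estimates for random walks.

Let $F \in \mathcal F$ with $F \gtrsim r$. For large $t$ define $\rho = \rho(t)$ by $\rho^2F(\rho) = t$. We say that $G$ {\em has profile} $F$ if
\[
\log\Fol(r) \asymp F(r) \quad \text{and} \quad -\log p(t) \asymp F(\rho(t)).
\]
Profile $r^k$ means \eqref{I}, and profile $r^k\log r$ means \eqref{II}. Up to constant factors in the argument and in the value, $p$ and $\Fol$ do not depend on $\mu$ or $S$ and are invariant under quasi-isometries (see \cite{PSC1} and \cite{Erschler}). So we may pass to subgroups of finite index. We may also assume that $S$ is symmetric, that $e \in S$, and that $\mu$ is uniform on $S$.

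The following lemma is a Nash inequality. Its proof is the Riesz product argument familiar from the study of popular differences in additive combinatorics (see \cite{SY}).

\begin{lemma}\label{nash}
Let $H$ be a subgroup of a group $G$ and $\pi\colon H \to M$ a homomorphism to an abelian group. Let $D$ be a finite family in $H$ whose image in $M$ is dissociated. If $\varphi\colon G \to \RR$ is finitely supported and $\|\varphi(\cdot\,d)-\varphi\|_2^2 \le \|\varphi\|_2^2$ for all $d \in D$, then
\[
\|\varphi\|_1^2 \ge e^{|D|/8}\|\varphi\|_2^2.
\]
\end{lemma}

\begin{proof}
We may assume $\|\varphi\|_2 = 1$. The hypothesis says that $\langle\varphi(\cdot\,d),\varphi\rangle \ge 1/2$. For each $g$ in a set of representatives of $G/H$, define a function on $M$ by
\[
\varphi_g(z) = \Big(\sum_{h \in \pi^{-1}(z)}\varphi(gh)^2\Big)^{1/2}.
\]
Then $\sum_g\|\varphi_g\|_2^2 = 1$ and $\sum_g\|\varphi_g\|_1 \le \|\varphi\|_1$. By the Cauchy--Schwarz inequality, $\sum_g\langle\varphi_g(\cdot+\pi d),\varphi_g\rangle \ge 1/2$ for $d \in D$. Therefore $w = \sum_g|\widehat{\varphi_g}|^2$ is a probability density on the compact dual group of $M$, with
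\[
w \le \|\varphi\|_1^2 \quad \text{and} \quad \int\re\chi(\pi d)\,w(\chi)\,d\chi \ge \tfrac12 \quad (d \in D).
\]
We apply Jensen's inequality and the bound $e^{x/2} \le \cosh\frac12+x\sinh\frac12$, valid for $|x| \le 1$. This gives
\[
e^{|D|/4} \le \int\prod_{d \in D}e^{\re\chi(\pi d)/2}\,w(\chi)\,d\chi \le \|\varphi\|_1^2\int\prod_{d \in D}\big(\cosh\tfrac12+\re\chi(\pi d)\sinh\tfrac12\big)\,d\chi.
\]
Since the $\pi d$ are dissociated, the last integral equals $(\cosh\frac12)^{|D|}$, which is at most $e^{|D|/8}$.
\end{proof}

The passage from a Nash inequality to the return probability is standard \cite{Coulhon}. We will need it for direct powers of $G$.

\begin{prop}\label{lower}
Let $F \in \mathcal F$ with $F \gtrsim r$. Suppose that there are constants $J, C$, a subgroup $H$ of $G^J$ and a homomorphism $\pi$ from $H$ to an abelian group with the following property: for every $r$ there is a family $D_r$ of at least $F(r)/C$ elements of $H$, of word length at most $Cr$ in $G^J$, whose image under $\pi$ is dissociated. Then $\log\Fol(r) \gtrsim F(r)$ and $-\log p(t) \gtrsim F(\rho(t))$ for the group $G$.
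\end{prop}

\begin{proof}
We use the generating set $S^J$ of $G^J$. Let $V \subseteq G$ be a nonempty finite set with $|Vs\setminus V| \le |V|/(2CJr)$ for all $s \in S$. Then the symmetric difference of $V^Jd$ and $V^J$ has at most $|V^J|$ elements for all $d \in D_r$. Lemma~\ref{nash}, applied to the characteristic function of $V^J$, gives $|V|^J \ge e^{|D_r|/8}$. This proves the first assertion.

The return probability of $G^J$ is $p(t)^J$, so for the second assertion we may assume $J = 1$. Let $\varphi_t = \mu^{*t}$. Then $\|\varphi_t\|_1 = 1$ and $\|\varphi_t\|_2^2 = p(t)$. For some constant $c > 0$ we have
\[
p(t)-p(t+1) = \frac12\sum_g\mu^{*2}(g)\|\varphi_t(\cdot\,g)-\varphi_t\|_2^2 \ge c\max_{s \in S}\|\varphi_t(\cdot\,s)-\varphi_t\|_2^2.
\]
Suppose that $p(t) > e^{-|D_r|/8}$. By Lemma~\ref{nash}, some $d \in D_r$ satisfies $\|\varphi_t(\cdot\,d)-\varphi_t\|_2^2 > p(t)$. By the triangle inequality, $p(t)-p(t+1) \ge c\,p(t)/(Cr)^2$. Since $p$ is nonincreasing, it follows that
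\[
p(t) \le \max\big(e^{-|D_r|/8},\,e^{-ct/(Cr)^2}\big)
\]
for all $t$ and $r$. Now take $r = \lceil\rho(t)\rceil$.
\end{proof}

For the opposite estimates, assume that $G$ has a normal subgroup $N$ with $G/N = \ZZ^n$. The extension need not split. We use the convention $[g,h] = ghg^{-1}h^{-1}$. Let $x_1 \upto x_n \in G$ lift the standard basis. Choose a finite symmetric set $Y \subseteq N$ that contains $e$ and all $[x_i^{\pm1},x_j]$, such that $S = Y\cup\{x_1^{\pm1} \upto x_n^{\pm1}\}$ generates $G$. For $q \in \ZZ^n$ and $y \in Y$ put
\begin{equation}\label{Yr}
\sigma(q) = x_1^{q_1}\cdots x_n^{q_n}, \quad y(q) = \sigma(q)\,y\,\sigma(q)^{-1}, \quad Y_r = \{y(q) \mid y \in Y,\ q \in B_r\}.
\end{equation}
Note that $y(q)^j$ has word length $O(j+|q|)$. We write $Y_r^L$ for the set of products of $L$ elements of $Y_r$. The next proof uses test functions in the manner of \cite{CGP}.

\begin{prop}\label{upper}
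Let $F \in \mathcal F$ with $F \gtrsim \log r$. Suppose that $\log|Y_r^{r^a}| \lesssim F(r)$ for every fixed integer $a \ge 1$.
\begin{enumerate}
\item If $F = \log r$, then $G$ is virtually nilpotent.
\item If $F \gtrsim r$, then $\log\Fol(r) \lesssim F(r)$ and $-\log p(t) \lesssim F(\rho(t))$.
\end{enumerate}
\end{prop}

\begin{proof}
For $s \in S$ with image $\bar s \in \ZZ^n$, define $\kappa_s(q) \in N$ by
\[
\sigma(q)s = \kappa_s(q)\,\sigma(q+\bar s).
\]
Let $T_r$ be the set of all $\kappa_s(q)^{\pm1}$ with $s \in S$ and $q \in B_r$.

For $y \in Y$ we have $\kappa_y(q) = y(q)$. For $s = x_i$, write $\sigma(q) = gh$ with $g = x_1^{q_1}\cdots x_i^{q_i}$. Then $\kappa_s(q) = g[h,x_i]g^{-1}$. We expand this letter by letter, using the identity $[h'x,x_i] = h'[x,x_i]h'^{-1}[h',x_i]$. For each prefix $h'$ of $h$, the element $gh'$ has the form $\sigma(q')$ with $|q'| \le |q|$. So $\kappa_s(q)$ is a product of at most $nr$ elements of $Y_r$ if $q \in B_r$. Finally, $\kappa_{s^{-1}}(q) = \kappa_s(q-\bar s)^{-1}$. Thus $T_r \subseteq Y_{r+1}^{(n+1)(r+1)}$, and hence
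\[
\log|T_r^{r^a}| \lesssim F(r) \quad \text{for every fixed } a.
\]

(a) The ball of radius $r$ in $G$ is contained in $T_r^r\sigma(B_r)$. So $G$ has polynomial growth, and it is virtually nilpotent by Gromov's theorem \cite{Gromov}.

(b) Fix $a$ with $r^2F(r) = o(r^a)$. For large $r$ there is $j < r^a$ with $|T_r^{j+1}| \le (1+r^{-2})|T_r^j|$, because otherwise $\log|T_r^{r^a}| \ge r^{a-2}/2$. The set $U = T_r^j$ satisfies
\[
|U\kappa\setminus U| \le |U|/r^2 \quad \text{for all } \kappa \in T_r.
\]
Put $V = U\sigma(B_r)$. Then $\log|V| \lesssim F(r)$ and
\[
|Vs\setminus V| \le \Big(\frac1{2r+1}+\frac1{r^2}\Big)|V| \le \frac{|V|}r
\]
for all $s \in S$. This proves the bound for $\Fol$.

Let $\psi(q) = \max(0,1-|q|/r)$, and define $\varphi(u\sigma(q)) = 1_U(u)\psi(q)$ for $u \in N$. Then $\varphi$ is supported in $V$. At the point $u\sigma(q)$, the function $\varphi(\cdot\,s)-\varphi$ has the value
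\[
1_U(u\kappa_s(q))\big(\psi(q+\bar s)-\psi(q)\big)+\big(1_U(u\kappa_s(q))-1_U(u)\big)\psi(q).
\]
It follows that $\|\varphi(\cdot\,s)-\varphi\|_2^2 \lesssim r^{-2}\|\varphi\|_2^2$. Hence $\langle\varphi*\mu,\varphi\rangle \ge (1-Cr^{-2})\|\varphi\|_2^2$ for some constant $C$. We apply Jensen's inequality to the spectral measure of $\varphi$ and use that $\mu^{*2t}$ attains its maximum at $e$. For large $r$ we get
\[
(1-Cr^{-2})^{2t}\|\varphi\|_2^2 \le \langle\varphi*\mu^{*2t},\varphi\rangle \le p(t)\|\varphi\|_1^2 \le p(t)\,|V|\,\|\varphi\|_2^2.
\]
Thus $-\log p(t) \lesssim F(r)+t/r^2$, and we take $r = \lceil\rho(t)\rceil$.
\end{proof}

\section{Metabelian groups}

In this section we combine the above results to obtain an explicit formula for metabelian groups.

Let $G$ be finitely generated and metabelian. The derived subgroup $M = [G,G]$ is a finitely generated module over $\ZZ[Q]$, where $Q = G/M$. The definitions of Section 1 depend only on the rings $\ZZ[Q]/P$ and on the images of $Q$ in them. So cyclotomic primes and the function $F_M$ make sense also when $Q$ has torsion.

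\begin{theorem}\label{metabelian}
Let $G$ be a finitely generated metabelian group that is not virtually nilpotent. Let $d$ be the Krull dimension of the $\ZZ[Q]$-module $M = [G,G]$.
\begin{enumerate}
\item If some $d$-dimensional prime in the support of $M$ is not cyclotomic, then $d \ge 1$ and $G$ satisfies \eqref{I} with $k = d$.
\item Otherwise, $d \ge 2$ and $G$ satisfies \eqref{II} with $k = d-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (a) we have $F_M = r^d$, and in case (b) we have $F_M = r^{d-1}\log r$. So we must show that $F_M \gtrsim r$ and that $G$ has profile $F_M$.

Let $Q_0 \cong \ZZ^n$ be a subgroup of finite index in $Q$. The support of $M$ over $\ZZ[Q_0]$ consists of the contractions of the primes in its support over $\ZZ[Q]$. Contraction preserves the dimension, the characteristic and the rank of the group of monomials. So $F_M$ does not change if we replace $G$ by the preimage of $Q_0$ and keep $M$.

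We use the notation \eqref{Yr} with $N = M$, and we choose $Y$ so that it generates $M$ as a $\Lambda$-module. In additive notation, $y(q) = X^qy$ and $Y_r^L \subseteq \Sigma(Y;r,L)$. By Theorem~\ref{module}(b), Proposition~\ref{upper} applies with $F = \max(\log r,F_M)$. Since $G$ is not virtually nilpotent, $F = F_M \gtrsim r$, and we obtain one half of the estimates. The elements $jX^qy = y(q)^j$ of Theorem~\ref{module}(a) have word length $O(r)$. So Proposition~\ref{lower} applies with $J = 1$ and $H = M$, and it gives the other half.
\end{proof}

\begin{ex}
Baumslag's group is $\ZZ[x^{\pm1},(1+x)^{-1}]\rtimes\ZZ^2$, where the generators of $\ZZ^2$ act by multiplication with $x$ and $1+x$. Its derived subgroup is the whole ring, which has dimension two. The monomials have rank two, so the corresponding prime is not cyclotomic. Therefore
\[
-\log p(t) \asymp t^{1/2} \quad \text{and} \quad \log\Fol(r) \asymp r^2.
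\]
The derived subgroup of $\ZZ\wr\ZZ$ also has dimension two, and $\ZZ\wr\ZZ$ satisfies \eqref{II} with $k = 1$. Thus the Krull dimension alone does not even determine the exponent of $t$.
\end{ex}

Since the profile is invariant under quasi-isometries, we get the following consequence.

\begin{cor}
Among finitely generated metabelian groups of exponential growth, the function $F_{[G,G]}$ is a quasi-isometry invariant.
\end{cor}

\section{Generalization to linear groups}

In this section we treat arbitrary linear groups. The derived subgroup is no longer a module, and we will replace it by finitely many modules built from iterated commutators. We begin with a standard reduction.

\begin{lemma}\label{reduction}
Let $G$ be a finitely generated amenable linear group. After passing to a subgroup of finite index, we may assume that $G \subseteq \GL_m(K)$, where $K$ is a finite product of Artinian local rings, and that $G$ has a normal subgroup $N$ such that $G/N \cong \ZZ^n$ and, for some $\nu$,
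\begin{equation}\label{unipotent}
(g_1-1)\cdots(g_\nu-1) = 0 \quad \text{for all } g_1 \upto g_\nu \in N.
\end{equation}
\end{lemma}

\begin{proof}
The entries of the elements of $G$ generate a finitely generated ring. By primary decomposition, this ring embeds into a finite product $K$ of Artinian local rings. Over each residue field of $K$, the image of $G$ is virtually solvable by the Tits alternative \cite{Tits}. By the theorem of Lie, Kolchin and Mal'cev \cite[Theorem 3.6]{Wehrfritz}, it is virtually triangularizable over the algebraic closure. So we may assume that all these images are triangularizable.

Let $N$ be the common kernel of the diagonal characters. Then $G/N$ is abelian, and we may assume that it is torsion-free. A product of $m$ matrices $g-1$ with $g \in N$ has its entries in the nilradical of $K$. Since the nilradical is nilpotent, \eqref{unipotent} follows.
\end{proof}

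From now on we are in the situation of Lemma~\ref{reduction}, and we use the notation \eqref{Yr}. We write $\gamma_i$ for the terms of the lower central series. By \eqref{unipotent}, $\gamma_\nu(N) = 1$. Iterated commutators and Lie brackets are left-normed.

For $1 \le i < \nu$, consider the group of all functions $(\ZZ^n)^i \to N$ under pointwise multiplication. Let $\Delta_i$ be the subgroup generated by the functions
\begin{equation}\label{generators}
(q_1 \upto q_i) \longmapsto y(q_l+u), \qquad y \in Y,\quad 1 \le l \le i,\quad u \in \ZZ^n.
\end{equation}
The group $\ZZ^{ni}$ acts on $\Delta_i$ by translation of the argument. This makes $\gamma_i(\Delta_i)/\gamma_{i+1}(\Delta_i)$ a $\Lambda_{ni}$-module. For $\mathbf y = (y_1 \upto y_i) \in Y^i$, let $M_{\mathbf y}$ be the cyclic submodule generated by the class of the function
\[
c_{\mathbf y}(q_1 \upto q_i) = [y_1(q_1) \upto y_i(q_i)].
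\]
We define $F_G \in \mathcal F$ to be the maximum of $\log r$ and of the finitely many functions $F_{M_{\mathbf y}}$ with $\mathbf y \in Y^i$ and $1 \le i < \nu$. We shall see that $F_G$ is the profile of $G$ if $G$ is not virtually nilpotent.

The group $\Delta_i$ lies in an infinite power of $G$. The main use of linearity is that a finite power suffices.

\begin{lemma}\label{evaluation}
There is a finite set $Z \subseteq \ZZ^{ni}$ such that the restriction map $\Delta_i \to G^Z$ is injective.
\end{lemma}

\begin{proof}
Call a function $\ZZ^{ni} \to \Mat_m(K)$ {\em recurrent} if its translates span a finitely generated $K$-module. Constant functions are recurrent, and so are sums and products of recurrent functions. If $x$ is an invertible matrix and $\xi$ is a coordinate function, then $x^{\pm\xi}$ is recurrent, because its translates lie in the module $x^{\pm\xi}\Mat_m(K)$. Hence the generators \eqref{generators} are recurrent.

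These generators are translates of finitely many functions. So the $K$-module $\mathfrak U$ spanned by the functions $g-1$, where $g$ is a generator, is finitely generated. By \eqref{unipotent}, $\mathfrak U^\nu = 0$. Therefore
\[
\Delta_i \subseteq 1+\mathfrak V, \quad \text{where} \quad \mathfrak V = \mathfrak U+\mathfrak U^2+\cdots+\mathfrak U^{\nu-1}.
\]
The module $\mathfrak V$ has finite length. Its submodules of functions vanishing on $B_1, B_2, \ldots$ form a descending chain with intersection zero, so one of them is zero.
\end{proof}

\begin{prop}\label{linearlower}
If $F_G \gtrsim r$, then $\log\Fol(r) \gtrsim F_G(r)$ and $-\log p(t) \gtrsim F_G(\rho(t))$.
\end{prop}

\begin{proof}
Choose $\mathbf y \in Y^i$ with $F_{M_{\mathbf y}} = F_G$. By Lemma~\ref{evaluation} we may regard $H = \gamma_i(\Delta_i)$ as a subgroup of $G^Z$. Let $\pi$ be the projection onto $\gamma_i(\Delta_i)/\gamma_{i+1}(\Delta_i)$. Commutators are multilinear modulo $\gamma_{i+1}$. So for $u = (u_1 \upto u_i) \in \ZZ^{ni}$, the element $jX^u\pi(c_{\mathbf y})$ is the image of the function
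\[
(q_1 \upto q_i) \longmapsto [y_1(q_1+u_1)^j,\,y_2(q_2+u_2) \upto y_i(q_i+u_i)].
\]
Its values on the finite set $Z$ have word length $O(j+|u|)$. The assertion now follows from Theorem~\ref{module}(a) and Proposition~\ref{lower}.
\end{proof}

It remains to verify the hypothesis of Proposition~\ref{upper} for $F = F_G$. We do this separately in each local factor $K'$ of $K$, and we denote images in $\GL_m(K')$ by a bar. For positive residue characteristic we need a well-known degree bound. Let $\Lambda(r)$ be the group of Laurent polynomials with exponents in $B_r$.

\begin{lemma}\label{degree}
For every ideal $I$ of $\Lambda$ there are $f_1 \upto f_l \in I$ and a constant $C$ such that $I\cap\Lambda(r) \subseteq \sum_jf_j\Lambda(Cr)$ for all $r$.
\end{lemma}

\begin{proof}
Write $\Lambda$ as a quotient of the polynomial ring over $\ZZ$ in $2n$ variables, which map to the $X_i^{\pm1}$. Let $\tilde I$ be the preimage of $I$. Choose finitely many elements of $\tilde I$ whose forms of highest degree generate the ideal of all such forms. By induction on the degree, every $g \in \tilde I$ is a combination of these elements with coefficients of degree at most $\deg g$. Since an element of $\Lambda(r)$ has a preimage of degree at most $nr$, the assertion follows.
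\end{proof}

\begin{lemma}\label{charp}
If $K'$ has positive residue characteristic, then the group $H_r$ generated by $\overline{Y_r}$ is finite and $\log|H_r| \lesssim F_G(r)$.
\end{lemma}

\begin{proof}
A power of a prime number vanishes in $K'$. So the binomial theorem and \eqref{unipotent} show that $\overline N$ has a finite exponent $\varepsilon$. We prove that $\log|\gamma_i(H_r)| \lesssim F_G(r)$ by descending induction on $i$. For $i = \nu$ there is nothing to prove.

Let $i < \nu$ and $\mathbf y \in Y^i$. Let $I \subseteq \Lambda_{ni}$ be the annihilator of $M_{\mathbf y}$, and choose $f_1 \upto f_l$ and $C \geq 1$ as in Lemma~\ref{degree}. If $f_j = \sum_ua_uX^u$, then the function $\prod_uc_{\mathbf y}(\cdot+u)^{a_u}$, with the factors in any fixed order, lies in $\gamma_{i+1}(\Delta_i)$. So it lies in $\gamma_{i+1}$ of a subgroup generated by finitely many of the functions \eqref{generators}. Evaluating at $q$, we find a constant $r_0$ such that
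\begin{equation}\label{relation}
\prod_u\overline{c_{\mathbf y}(q+u)}^{\,a_u} \in \gamma_{i+1}(H_{|q|+r_0})
\end{equation}
for all $q$ and $j$. We may assume that all $f_j$ lie in $\Lambda(r_0)$, and that the same $C$ and $r_0$ work for all $\mathbf y \in Y^i$.

Put $R = Cr+r_0$, and consider the homomorphism
\[
\theta_{\mathbf y}\colon\Lambda(R) \longrightarrow \gamma_i(H_R)/\gamma_{i+1}(H_R), \qquad X^q \longmapsto \overline{c_{\mathbf y}(q)}.
\]
By \eqref{relation} it vanishes on each $f_j\Lambda(Cr)$, and hence on $I\cap\Lambda(r)$. So $\theta_{\mathbf y}(\Lambda(r))$ is a quotient of the image of $\Lambda(r)$ in $M_{\mathbf y}$, and it is killed by $\varepsilon$. Its order is therefore at most $|\Sigma(\{c_{\mathbf y}\};r,\varepsilon)|$, computed in $M_{\mathbf y}$. By Theorem~\ref{module}(b), this is $e^{O(F_G(r))}$.

The image of $\gamma_i(H_r)$ in $\gamma_i(H_R)/\gamma_{i+1}(H_R)$ is generated by the commutators of weight $i$ in the elements of $\overline{Y_r}$. So it is the sum of the groups $\theta_{\mathbf y}(\Lambda(r))$ with $\mathbf y \in Y^i$. It follows that
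\[
\log|\gamma_i(H_r)| \le \log|\gamma_{i+1}(H_R)|+O(F_G(r)).
\]
Since $R = O(r)$, the induction hypothesis completes the proof.
\end{proof}

In characteristic zero this argument would require bounds on the coefficients in Lemma~\ref{degree}. We avoid them by passing to the Lie algebra.

\begin{lemma}\label{charzero}
If $K'$ has residue characteristic zero, then $\log|\overline{Y_r}^{\,r^a}| \lesssim F_G(r)$ for every fixed integer $a \ge 1$.
\end{lemma}

\begin{proof}
The ring $K'$ contains $\QQ$. By \eqref{unipotent}, the logarithm series defines an injective map on $\overline N$, and all brackets of $\nu$ logarithms vanish. For $\mathbf y \in Y^i$ put
\[
b_{\mathbf y}(q_1 \upto q_i) = \big[\log\overline{y_1(q_1)} \upto \log\overline{y_i(q_i)}\big] \in \Mat_m(K').
\]
Let $V_{\mathbf y}$ be the $\Lambda_{ni}$-module of functions generated by $b_{\mathbf y}$. We claim that
\begin{equation}\label{lie}
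F_{V_{\mathbf y}} \lesssim F_G.
\end{equation}
We use descending induction on $i$. For $i \ge \nu$ we have $V_{\mathbf y} = 0$.

Let $i < \nu$. Let $\LL$ be the Lie algebra over $\QQ$ generated by the logarithms of the images of the functions \eqref{generators}, and let $\LL^j$ be its lower central series. By the Baker--Campbell--Hausdorff formula, $g \mapsto \log\bar g$ induces a $\Lambda_{ni}$-linear map
\[
\gamma_i(\Delta_i)/\gamma_{i+1}(\Delta_i) \longrightarrow \LL^i/\LL^{i+1},
\]
which sends the class of $c_{\mathbf y}$ to the class of $b_{\mathbf y}$. Put $W = V_{\mathbf y}\cap\LL^{i+1}$. Then $V_{\mathbf y}/W$ is a quotient of $M_{\mathbf y}$, so $F_{V_{\mathbf y}/W} \lesssim F_G$.

The module $W$ is finitely generated and has no $\ZZ$-torsion. Multiplication by a common denominator embeds it into a finite sum of modules $\Lambda_{ni}w$, where each $w$ is a bracket of some weight $i' > i$ in the generators of $\LL$. Such a bracket has the form $w = b_{\mathbf y'}\circ\alpha$, with $\mathbf y' \in Y^{i'}$ and an affine map $\alpha\colon\ZZ^{ni} \to \ZZ^{ni'}$. Let $\Lambda_{ni}$ act on $V_{\mathbf y'}$ through the linear part of $\alpha$. Then composition with $\alpha$ maps the submodule $\Lambda_{ni}b_{\mathbf y'}$ linearly onto $\Lambda_{ni}w$. By Corollary~\ref{restriction} and the induction hypothesis,
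\[
F_{\Lambda_{ni}w} \lesssim F_{V_{\mathbf y'}} \lesssim F_G.
\]
Now \eqref{exact} gives $F_W \lesssim F_G$, and then \eqref{lie}.

Let $g = g_1\cdots g_L$ with $g_j \in \overline{Y_r}$. By the Baker--Campbell--Hausdorff formula in Dynkin's form,
\[
\log g = \sum_{i<\nu}\ \sum_{1 \le j_1 \upto j_i \le L}\beta_{j_1\ldots j_i}\,[\log g_{j_1} \upto \log g_{j_i}].
\]
The rational number $\beta_{j_1\ldots j_i}$ depends only on the relative order of the indices. So only finitely many coefficients occur, and they are independent of $L$. Let $b$ be their common denominator. Then $b\log g$ is a sum, over all $i < \nu$ and $\mathbf y \in Y^i$, of the values at the origin of elements of $\Sigma(\{b_{\mathbf y}\};r,CL^\nu)$, where $C$ is a constant. For $L = r^a$, Theorem~\ref{module}(b) and \eqref{lie} show that there are only $e^{O(F_G(r))}$ such sums. Since $b\log g$ determines $g$, the assertion follows.
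\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $K$ be a commutative ring and $G$ a finitely generated subgroup of $\GL_m(K)$. Exactly one of the following holds.
\begin{enumerate}
\item $G$ is virtually nilpotent, and $p(t) \asymp t^{-D/2}$, where $D$ is its degree of growth.
\item There is an integer $k \ge 1$ such that
\[
-\log p(t) \asymp t^{\frac k{k+2}} \quad \text{and} \quad \log\Fol(r) \asymp r^k.
\]
\item There is an integer $k \ge 1$ such that
\[
-\log p(t) \asymp t^{\frac k{k+2}}(\log t)^{\frac2{k+2}} \quad \text{and} \quad \log\Fol(r) \asymp r^k\log r.
\]
\item $G$ is not amenable, and $-\log p(t) \asymp t$.
\end{enumerate}
\end{theorem}

\begin{proof}
The cases exclude each other, and the estimates in (a) and (d) are those of Varopoulos and Kesten. So let $G$ be amenable and not virtually nilpotent. We may assume that we are in the situation of Lemma~\ref{reduction}.

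The set $Y_r^{r^a}$ embeds into the product of its images over the local factors of $K$. By Lemmas~\ref{charp} and~\ref{charzero}, $\log|Y_r^{r^a}| \lesssim F_G(r)$ for every $a$. Proposition~\ref{upper}(a) shows that $F_G \neq \log r$. Hence $F_G$ is $r^k$ or $r^k\log r$ with $k \ge 1$. By Propositions~\ref{upper}(b) and~\ref{linearlower}, $G$ has profile $F_G$.
\end{proof}

All cases occur. The group $(\ZZ/2)\wr\ZZ^k$ is linear over $\FF_2[X_1^{\pm1} \upto X_k^{\pm1}]$, and $\ZZ\wr\ZZ^k$ is linear over $\Lambda_k$. The following example shows that commutators of higher weight cannot be omitted from the definition of $F_G$.

\begin{ex}
Let $G \subseteq \GL_3(\FF_2(u,v))$ be generated by the diagonal matrices with entries $(u,1,1)$ and $(1,1,v)$ and by the elementary matrices $e_{12}(1)$ and $e_{23}(1)$. Let $N$ be the subgroup of unipotent elements. Then $G/[N,N]$ is a product of two copies of $(\ZZ/2)\wr\ZZ$, which has profile $r$. On the other hand, the commutators $e_{13}(u^iv^j)$ with $|i|,|j| \le r$ are dissociated and have word length $O(r)$, and $Y_r$ generates a group of order $2^{O(r^2)}$. So $G$ has profile $r^2$.
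\end{ex}

\begin{remark*}
Theorem~\ref{main} shows that $\log(-\log p(t))/\log t$ converges for every nontrivial finitely generated linear group, and that the limit is $0$, $1$ or $k/(k+2)$ for an integer $k \ge 1$. By \cite{BZ}, this does not extend to arbitrary solvable groups.
\end{remark*}

\begin{thebibliography}{99}

\bibitem{Alexopoulos}
Alexopoulos, G.: \emph{A lower estimate for central probabilities on polycyclic groups}, Canad. J. Math. \textbf{44}, 897--910 (1992)

\bibitem{Boyd}
Boyd, D.~W.: \emph{Kronecker's theorem and Lehmer's problem for polynomials in several variables}, J. Number Theory \textbf{13}, 116--121 (1981)

\bibitem{BZ}
Brieussel, J., Zheng, T.: \emph{Speed of random walks, isoperimetry and compression of finitely generated groups}, Ann. of Math. \textbf{193}, 1--105 (2021)

\bibitem{Coulhon}
Coulhon, T.: \emph{Ultracontractivity and Nash type inequalities}, J. Funct. Anal. \textbf{141}, 510--539 (1996)

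\bibitem{CGP}
Coulhon, T., Grigor'yan, A., Pittet, C.: \emph{A geometric approach to on-diagonal heat kernel lower bounds on groups}, Ann. Inst. Fourier \textbf{51}, 1763--1827 (2001)

\bibitem{Erschler}
Erschler, A.: \emph{On isoperimetric profiles of finitely generated groups}, Geom. Dedicata \textbf{100}, 157--171 (2003)

\bibitem{EF}
Erschler, A., Frisch, J.: \emph{Poisson boundary of group extensions}, preprint (2022)

\bibitem{EFR}
Erschler, A., Frisch, J., Rychnovsky, M.: \emph{Poisson boundary of upper-triangular matrix groups}, preprint (2023)

\bibitem{EZ}
Erschler, A., Zheng, T.: \emph{Isoperimetric inequalities, shapes of F\o lner sets and groups with Shalom's property $H_{\mathrm{FD}}$}, Ann. Inst. Fourier \textbf{70}, 1363--1402 (2020)

\bibitem{Gromov}
Gromov, M.: \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES \textbf{53}, 53--78 (1981)

\bibitem{Jacoboni}
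Jacoboni, L.: \emph{Metabelian groups with large return probability}, Ann. Inst. Fourier \textbf{69}, 2121--2167 (2019)

\bibitem{KT}
Kemper, G., Trung, N.~V.: \emph{Krull dimension and monomial orders}, J. Algebra \textbf{399}, 782--800 (2014)

\bibitem{KerrLi}
Kerr, D., Li, H.: \emph{Independence in topological and $C^*$-dynamics}, Math. Ann. \textbf{338}, 869--926 (2007)

\bibitem{Kesten}
Kesten, H.: \emph{Full Banach mean values on countable groups}, Math. Scand. \textbf{7}, 146--156 (1959)

\bibitem{KL}
Kropholler, P., Lorensen, K.: \emph{Virtually torsion-free covers of minimax groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53}, 125--171 (2020)

\bibitem{LSW}
Lind, D., Schmidt, K., Ward, T.: \emph{Mahler measure and entropy for commuting automorphisms of compact groups}, Invent. Math. \textbf{101}, 593--629 (1990)

\bibitem{Lombardi}
Lombardi, H.: \emph{Dimension de Krull, Nullstellens\"atze et \'evaluation dynamique}, Math. Z. \textbf{242}, 23--46 (2002)

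\bibitem{PSC1}
Pittet, C., Saloff-Coste, L.: \emph{On the stability of the behavior of random walks on groups}, J. Geom. Anal. \textbf{10}, 713--737 (2000)

\bibitem{PSC2}
Pittet, C., Saloff-Coste, L.: \emph{On random walks on wreath products}, Ann. Probab. \textbf{30}, 948--977 (2002)

\bibitem{PSC3}
Pittet, C., Saloff-Coste, L.: \emph{Random walks on finite rank solvable groups}, J. Eur. Math. Soc. \textbf{5}, 313--342 (2003)

\bibitem{SC}
Saloff-Coste, L.: \emph{Probability on groups: random walks and invariant diffusions}, Notices Amer. Math. Soc. \textbf{48}, 968--977 (2001)

\bibitem{SCZ}
Saloff-Coste, L., Zheng, T.: \emph{Random walks on free solvable groups}, Math. Z. \textbf{279}, 811--848 (2015)

\bibitem{SY}
Shkredov, I.~D., Yekhanin, S.: \emph{Sets with large additive energy and symmetric sets}, J. Combin. Theory Ser. A \textbf{118}, 1086--1093 (2011)

\bibitem{Smyth}
Smyth, C.~J.: \emph{A Kronecker-type theorem for complex polynomials in several variables}, Canad. Math. Bull. \textbf{24}, 447--452 (1981)

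\bibitem{Tits}
Tits, J.: \emph{Free subgroups in linear groups}, J. Algebra \textbf{20}, 250--270 (1972)

\bibitem{VSC}
Varopoulos, N.~Th., Saloff-Coste, L., Coulhon, T.: \emph{Analysis and Geometry on Groups}, Cambridge University Press, Cambridge (1992)

\bibitem{Wehrfritz}
Wehrfritz, B.~A.~F.: \emph{Infinite Linear Groups}, Springer-Verlag, Berlin (1973)

\end{thebibliography}
\end{document}
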